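\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Diffusion of particles with short-range repulsion:\\ error bounds to all orders in the concentration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A system of $N$ Brownian particles with a repulsive potential of range $\epsilon$ is studied at a small fixed concentration. Its one-particle density is proved to follow the nonlinear diffusion equation given by the full virial series, with a weak error $O(\epsilon^2\log(1/\epsilon))$ in two dimensions and $O(\epsilon^2)$ in three. The proof covers every nonincreasing potential of finite range in two dimensions, hard discs included, and potentials with power-law singularities in three. It justifies the matched-asymptotics model of Bruna, Chapman and Robinson and identifies the leading error of that model. The empirical density converges at the optimal rate $N^{-1/2}$, and its fluctuations out of equilibrium are Gaussian.
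\end{abstract}

\section{Introduction}

Colloids, ions and cells repel one another at close range, and populations of them are commonly modelled by a diffusion equation with a density-dependent coefficient. To rely on such an equation, one needs to know how far its solution is from the density of the particle system. In this paper we bound that difference for strong short-range repulsion.

The standard particle model is
\begin{equation}\label{sde}
\ud X_i=\sqrt2\,\ud W_i+f(X_i)\,\ud t-\sum_{j\ne i}\nabla_{x_i}u(|X_i-X_j|/\epsilon)\,\ud t,\qquad i=1,\dots,N,
\end{equation}
on the unit torus $\Omega$ in $d$ dimensions. The $W_i$ are independent Brownian motions, $f$ is an external force, and $\phi=N\epsilon^d$ measures the concentration. Using matched asymptotic expansions (MAE), Bruna, Chapman and Robinson \cite{BCR} obtained
\begin{equation}\label{mae}
\partial_tp=\nabla\cdot\big\{[1+\alpha_u(N-1)\epsilon^dp]\nabla p-fp\big\},\qquad
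\alpha_u=\int_{\mathbb R^d}\big(1-e^{-u(|y|)}\big)\,\ud y,
\end{equation}
extending the hard-sphere calculation of \cite{BC}. Unlike the mean-field closure, this model makes sense for very singular potentials. However, its derivation is formal and stops at first order in $\phi$.

Rigorous results at fixed $\phi$ come from the theory of hydrodynamic limits. In one dimension, Rost \cite{Rost} and Gavish, Nyquist and Peletier \cite{GNP} treat hard rods, and Varadhan \cite{Var} treats smooth potentials. In higher dimensions the closest result is that of Butt\`a and Lebowitz \cite{BL}, who use Yau's relative entropy method \cite{Yau}. It holds throughout the one-phase region, but it requires a $C^1$ potential of compact support and gives no rate. Uchiyama \cite{Uch} allows unbounded potentials, subject to a hypothesis on the concentration of particles. Spohn \cite{Spo} obtains Gaussian fluctuations for smooth potentials in equilibrium.

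Rates are known for other classes of systems. Kim and Park \cite{KP} obtain them for moderate interactions, where $N\epsilon^d\to\infty$. For exclusion processes on a lattice with $d\le3$, Jara and Menezes \cite{JM} and Landim and Sethuraman \cite{LS} prove entropy bounds strong enough to give nonequilibrium fluctuations. We know of no such results for \eqref{sde} at fixed $\phi$ with $d\ge2$, and of no proof of the hydrodynamic limit for hard discs.

Here we take $d=2$ or $3$ and compare the one-particle density $p_N$ of \eqref{sde} with the solution of
\begin{equation}\label{virial}
\partial_tp=\Delta\Pi(p)-\nabla\cdot(fp),\qquad \Pi(p)=p+\tfrac12\alpha_u\phi p^2+B_3\phi^2p^3+\cdots,
\end{equation}
where $\Pi$ is the equilibrium pressure. This is the equation found in \cite{Var,BL}. For $\epsilon\le\phi\le\phi_0$ and initial data in local equilibrium, we prove that
\begin{equation}\label{main}
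\sup_{t\le T}\Big|\int_\Omega\psi\,(p_N-p)\,\ud x\Big|\le C\|\psi\|_{C^5}\frac{\cE}{N},\qquad
\cE=\begin{cases}\log(1/\epsilon),&d=2,\\ 1/\epsilon,&d=3.\end{cases}
\end{equation}
The potential may be singular, and for $d=2$ it may have a hard core. Behind \eqref{main} is a bound $O(\cE)$ on the relative entropy with respect to local equilibrium, in place of the $o(N)$ of \cite{BL}.

Section \ref{sec:model} gives the assumptions on the particle model, and section \ref{sec:closure} describes the closure leading to \eqref{virial}. In section \ref{sec:error} we estimate the error of this closure and arrive at Theorem \ref{thm}. In section \ref{sec:results} we apply the theorem to hard discs, to the MAE model and to fluctuations. Section \ref{sec:disc} discusses its limitations.

\section{Individual-based model}\label{sec:model}

We assume that $u:(0,\infty)\to[0,\infty]$ is nonincreasing and left-continuous, vanishes for $r>1$, and is not identically zero. For $d=2$ nothing more is needed. For $d=3$ we also assume that $u$ is finite and locally Lipschitz, with
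\begin{equation}\label{soft}
r|u'(r)|\le C\,(1+u(r)).
\end{equation}
The inverse-power, exponential and Yukawa potentials of \cite{BCR} satisfy \eqref{soft} once they are cut off and shifted to vanish at a finite distance. The force $f$ is smooth and need not be a gradient.

Let $U=\sum_{i<j}u(|x_i-x_j|/\epsilon)$. For a vector field $v$ and a function $\psi$ on $\Omega$ we write $\vec v=(v(x_1),\dots,v(x_N))$ and $\la\psi\ra=\sum_i\psi(x_i)$. The joint density $P=Fe^{-U}$ solves the Fokker--Planck equation in the weak form
\begin{equation}\label{fp}
\frac{\ud}{\ud t}\int_{\Omega^N}gP\,\ud\vec x=-\int_{\Omega^N}\nabla g\cdot(\nabla F-F\vec f\,)\,e^{-U}\ud\vec x .
\end{equation}
Here $F$ and $g$ belong to the closure of the smooth functions in $H^1(e^{-U}\ud\vec x)$. For hard discs this encodes reflection at contact. By standard variational theory, a bounded initial value of $F$ gives a unique solution. It obeys the comparison principle and lies in $L^q(e^{-U}\ud\vec x)$ for all $q<\infty$. We write $p_N$ for the first marginal of $P$ and $\E_P$ for expectation under $P$.

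We fix $T>0$ and a smooth positive probability density $p_0$, and suppose that $\epsilon\le\phi\le\phi_0$. Constants $C$ may depend on $u,f,p_0,T$, but not on $N,\epsilon,t$. The threshold $\phi_0$ will be decreased finitely many times, which does not increase these constants. In particular $\epsilon$ is small and $N\ge\epsilon^{1-d}$ is large. We note that
\begin{equation}\label{sizes}
\log N+N\epsilon^2\le C\cE,\qquad \cE\le C\sqrt N .
\end{equation}

\section{Local-equilibrium closure}\label{sec:closure}

\subsection{The virial equation}

Let $\varphi_n(y_1,\dots,y_n)$ be the sum, over connected graphs on $n$ vertices, of the product of $e^{-u(|y_i-y_j|)}-1$ over the edges. Let $I_n$ be its integral over $y_2,\dots,y_n\in\mathbb R^d$. Since $u\ge0$, Penrose's tree bound \cite{Pen} states that
\begin{equation}\label{tree}
\int|\varphi_n|\,\ud y_2\cdots\ud y_n\le n^{n-2}\alpha_u^{n-1}.
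\end{equation}
The activity $\zeta$, pressure $\Pi$ and chemical potential $\mu$ are defined by the Mayer series \cite[Chapter 4]{Rue}
\[
\phi p=\sum_{n\ge1}\frac{I_n\zeta^n}{(n-1)!},\qquad \phi\,\Pi(p)=\sum_{n\ge1}\frac{I_n\zeta^n}{n!},\qquad \mu(p)=\log(\zeta/\phi).
\]
For $p>0$ and small $\phi p$, the functions $\Pi$ and $\mu$ are analytic in $(\phi,p)$, and $\Pi'=p\mu'$. The expansion of $\Pi$ is that in \eqref{virial}, with
\[
B_3=\frac13\iint\big(1-e^{-u(|x|)}\big)\big(1-e^{-u(|y|)}\big)\big(1-e^{-u(|x-y|)}\big)\,\ud x\,\ud y>0 .
\]
At $\phi=0$, equation \eqref{virial} is linear and has a smooth positive solution starting from $p_0$. The implicit function theorem in parabolic H\"older spaces therefore gives a solution on $[0,T]$ for $\phi\le\phi_0$, analytic in $\phi$. It is bounded below and, by Schauder estimates, smooth, uniformly in $\phi$.

The closure replaces $P$ by the probability density
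\begin{equation}\label{loc}
P^{\rm loc}(\vec x,t)\propto e^{-U}\prod_i z(x_i,t),\qquad z=Ne^{\mu(p)} .
\end{equation}
This is the $N$-particle counterpart of the composite expansion $P_2\sim p\,p\,e^{-u}$ in \cite{BCR}. We take $P(\cdot,0)=P^{\rm loc}(\cdot,0)$.

It is easier to compute with a random number of particles. Let $\nu=\nu_t$ be the probability measure on finite configurations $\omega$ with weight $e^{-U}\prod z(x_i,t)/n!$ on $\Omega^n$, and let $\E$ be its expectation. Define $\rho$ and $\rho_\sigma$ by $\E\la\psi\ra=\int\psi\rho$ and $\Cov(\la\psi\ra,\la\sigma\ra)=\int\psi\rho_\sigma$. Then
\begin{equation}\label{rho}
\|\rho/N-p\|_{C^1}\le C\epsilon^2,\qquad \|\rho_\sigma/N-\sigma/\mu'(p)\|_\infty\le C\epsilon^2\|\sigma\|_{C^2}.
\end{equation}
Indeed, for $n<1/(2\epsilon)$ the $n$th term in the Mayer series of $\epsilon^d\rho(x)$ is
\[
\frac{\zeta(x)}{(n-1)!}\int\varphi_n(0,y_2,\dots,y_n)\prod_{j\ge2}\zeta(x+\epsilon y_j)\,\ud y_j ,
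\]
where $|y_j|\le n$. We expand in $\epsilon$. The linear term vanishes under $y\mapsto-y$, and by \eqref{tree} the remainders sum to $O(\phi\epsilon^2)$, as do the terms with $n\ge1/(2\epsilon)$. The same argument applies after differentiating in $x$. It also applies after replacing $\zeta$ by $\zeta e^{s\sigma}$ and differentiating at $s=0$, which gives $\rho_\sigma$.

\subsection{Equilibrium estimates}\label{sec:eq}

Let $L$ be the power of two with $1/2<\epsilon L\le1$. Here and in sections \ref{sec:int}--\ref{sec:size} we multiply lengths by $L$. The torus becomes $\Lambda$, a union of $L^d$ unit \emph{cells} $c$. The rescaled activity satisfies $\phi/C\le z\le C\phi$ and $|\nabla z|\le C\phi/L$. We put
\[
\beta(r)=e^{-u(r/(\epsilon L))},\qquad b(a,\omega)=\prod_{y\in\omega}\beta(|a-y|),
\]
so that $\beta(r)=1$ for $r>1$. We write $\omega\pm a$ for $\omega$ with a particle added or removed. The definition of $\nu$ gives
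\begin{equation}\label{gnz}
\E\sum_{x\in\omega}F(x,\omega-x)=\E\int F(a,\omega)\,z(a)\,b(a,\omega)\,\ud a .
\end{equation}

\paragraph{Concentration.}
Let $\osc_cF$ be the largest change in $F$ caused by altering $\omega$ inside $c$. K\"ulske \cite[Theorem 1]{Kul} shows that, if the Dobrushin interdependence matrix of a random field has row and column sums at most $1/2$, then for bounded $F$
\begin{equation}\label{conc}
\nu(|F-\E F|>s)\le2\exp\Big(-\frac{s^2}{C\sum_c(\osc_cF)^2}\Big).
\end{equation}
This applies to the field of cell configurations. The conditional law in a cell depends only on the adjacent cells and gives probability at least $1-C\phi$ to the empty configuration, so the sums are $O(\phi)$.

We call a centred random vector $\xi=(\xi_c)$ \emph{regular} if $|\xi_c|\le C$ and $\osc_{c'}\xi_c\le Ce^{-|c-c'|/4}$. By \eqref{conc} and Young's inequality, $\nu(|x\cdot\xi|>s)\le2e^{-s^2/C}$ for every unit vector $x$. Let $\|\cdot\|$ be a seminorm bounded by a constant times the Euclidean norm, and let $\mathsf G$ be a standard Gaussian vector. Talagrand's comparison theorem \cite[Theorems 8.5.5 and 8.6.1]{Ver} states that a vector with these tails satisfies $\nu(\|\xi\|>C(\E\|\mathsf G\|+s))\le2e^{-s^2}$. Hence, for a constant $\lambda>0$,
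\begin{equation}\label{tal}
\E\exp(\lambda\|\xi\|^2)\le2\exp\big(C(\E\|\mathsf G\|)^2\big).
\end{equation}

\paragraph{Components.}
An \emph{$r$-component} of $\omega$ is a connected component of the graph that joins particles at distance at most $r$. We use only $r\le9$. By \eqref{gnz}, the $n$-point correlation functions are at most $(C\phi)^n$. Counting spanning trees, the expected number of connected $k$-subsets is then at most $L^d(C\phi)^k$. For $g\ge0$, expanding $\prod_{\mathcal C}[1+(e^{g(|\mathcal C|)}-1)]$ over families of disjoint connected subsets gives in the same way
\begin{equation}\label{clus}
\E\exp\sum_{\text{$r$-components }\mathcal C}g(|\mathcal C|)\le\exp\Big(L^d\sum_{k\ge1}(C\phi)^k\big(e^{g(k)}-1\big)\Big).
\end{equation}

\paragraph{Particle number.}
The probabilities $\pi_n=\nu(|\omega|=n)$ satisfy
\begin{equation}\label{piN}
\pi_N\ge N^{-C}.
\end{equation}
To see this, note from \eqref{rho} that $|\omega|$ has mean $N+O(\sqrt N)$ and variance $O(N)$. So $\pi_{n_0}\ge1/(C\sqrt N)$ for some $n_0=N+O(\sqrt N)$. By \eqref{gnz}, $(n+1)\pi_{n+1}=\E[F;|\omega|=n]$, where $F=\int zb\,\ud a\le CN$ has mean $\E|\omega|$ and $\osc_cF\le C\phi$. Using \eqref{conc} with $s=\sqrt N\log N$, we find for $n=N+O(\sqrt N)$ that
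\[
\pi_{n+1}=\big(1+O(N^{-1/2}\log N)\big)\pi_n+O\big(e^{-(\log N)^2/C}\big).
\]
Iterating from $n_0$ to $N$ gives \eqref{piN}.

\section{Error of the closure}\label{sec:error}

Let $h$ be the density of $P$ with respect to $\nu_t$, with $h=0$ when $|\omega|\ne N$. For a vector field $v$ we define
\begin{equation}\label{defect}
\sigma_v=-\mu'(p)\,\nabla\cdot(pv),\qquad \cD_v(g)=\E[\vec v\cdot\nabla g]-\Cov(g,\la\sigma_v\ra).
\end{equation}
With $v_*=f-\nabla\mu(p)$, equation \eqref{virial} reads $\partial_tp=-\nabla\cdot(pv_*)$, so that $\partial_t\log z=\sigma_{v_*}$. Equation \eqref{fp} becomes
\begin{equation}\label{fph}
\frac{\ud}{\ud t}\E[gh]=-\E[\nabla g\cdot\nabla h]+\E[h\,\vec v_*\cdot\nabla g].
\end{equation}
For $\Theta(h)=h\log h$, or $\Theta(h)=h^q$ with $1<q\le2$, it follows that
\begin{equation}\label{theta}
\frac{\ud}{\ud t}\E\,\Theta(h)=-\E[\Theta''(h)|\nabla h|^2]+\cD_{v_*}\big(h\Theta'(h)-\Theta(h)\big).
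\end{equation}
As usual, this is justified in integrated form by using $\Theta(h+\delta)-\Theta(\delta)$ and letting $\delta\to0$.

Thus the defect $\cD_v$ measures the error of the closure. We shall write it as $\E[V\cdot\nabla g+Rg]$, with $|V|^2+|R|$ of size $\cE$. We fix $t$ and a field with $\|v\|_{C^3}\le C_0:=1+\sup\|v_*\|_{C^3}$. In rescaled units $v$ becomes $Lv(\cdot/L)$, so $|v|\le CL$ and $|\nabla v|+|\sigma_v|\le C$. Until Proposition \ref{prop}, $g$ is a symmetric $C^1$ function.

\subsection{Interaction integral}\label{sec:int}

Integrating by parts, symmetrizing over pairs and using \eqref{gnz} gives $\E[\vec v\cdot\nabla g-g\la\sigma_v\ra]=\E\int g(\omega+a)\,\Gamma_0(\ud a,\omega)$, where
\[
\Gamma_0=-[\nabla\cdot(zv)+z\sigma_v]\,b\,\ud a-\frac z2\sum_{y\in\omega}\frac{(v(a)-v(y))\cdot(a-y)}{|a-y|}\,\beta'(|a-y|)\,b(a,\omega-y)\,\ud a .
\]
If $\beta$ is not absolutely continuous, $\beta'(|a-y|)\,\ud a$ means surface measure on the sphere of radius $s$ about $y$, integrated against $\ud\beta(s)$.

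For every configuration, however crowded, we have
\begin{equation}\label{cone}
\int_c\sum_{y\in\omega}|a-y|\,\beta'(|a-y|)\,b(a,\omega-y)\,\ud a\le d\,3^d .
\end{equation}
This follows from the classical cone argument for the perimeter of a union of balls. Give the particles independent radii $s_y\in[0,1]$ with $\mathrm{Prob}(s_y<r)=\beta(r)$. Let $\mathcal S_y$ be the part of the sphere about $y$ that lies in $c$ and outside the other closed balls. The left side of \eqref{cone} is the mean of $\sum_ys_y\,\mathrm{area}(\mathcal S_y)$. The cone from $y$ to $\mathcal S_y$ has volume $s_y\,\mathrm{area}(\mathcal S_y)/d$ and lies within distance one of $c$. These cones are disjoint, because at a point $x$ of the cone the triangle inequality makes $y$ the unique maximizer of $s_y-|x-y|$.

Hence $G_e=\Gamma_0(e,\omega)$ satisfies $|G_e|\le C\phi$ for each cell $e$, and depends only on the particles within distance one of $e$. Put $G=\sum_eG_e$ and $D_ag=g(\omega+a)-g(\omega)$. Since $\cD_v(1)=0$, we have $\E G=-\E\la\sigma_v\ra$, and so
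\[
\cD_v(g)=\E\int D_ag\,\Gamma_0(\ud a)+\Cov(g,G).
\]

To rewrite the covariance we use the semigroup $S_\tau$ of the process in which particles die at rate one and are born at rate $zb\,\ud a$ (see \cite{BCC}). It is ergodic and reversible for $\nu$, with Dirichlet form $\E\int zb\,(D_ag)^2\ud a$. Therefore
\[
\Cov(g,G)=\E\int zb\,\Psi\,D_ag\,\ud a,\qquad \Psi(a,\omega)=\sum_e\int_0^\infty D_aS_\tau G_e\,\ud\tau .
\]
We couple two copies of the process with the same birth proposals (at rate $z$), acceptance variables and lifetimes. A discrepancy dies at rate one and creates others at rate at most $C\phi$. It can travel a distance $n+C$ only along a time-ordered chain of $n$ proposals, each within distance one of the last. Such a chain has probability at most $(C\phi\tau)^n/n!\le e^{\tau/8-n}$. It follows that
\[
|D_aS_\tau G_e|\le C\phi\min\big(e^{-\tau/2},e^{\tau/8-|a-e|}\big),\qquad \osc_cS_\tau G_e\le C\phi\,e^{\tau/8-|c-e|}.
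\]
The geometric mean of the first two bounds gives $|\Psi|\le C\phi$. The geometric mean of all three gives $\osc_c\Psi(a,\cdot)\le C\phi e^{-|a-c|/4}$. With $\Gamma=\Gamma_0+zb\Psi\,\ud a$ we obtain
\begin{gather}
\cD_v(g)=\E\int D_ag\,\Gamma(\ud a,\omega),\label{rep}\\
|\Gamma|(\ud a)\le Cz\Big[b(a,\omega)+\sum_{y\in\omega}|a-y|\,\beta'(|a-y|)\,b(a,\omega-y)\Big]\ud a .\label{dom}
\end{gather}
Taking $g=\la\psi\ra$ in \eqref{rep} shows that $\E\Gamma=-(\nabla\cdot(\rho v)+\rho_{\sigma_v})\,\ud a$. By \eqref{rho} and \eqref{cone},
\begin{equation}\label{mean}
|\E\Gamma(c)|\le C\phi L^{-2},\qquad |\Gamma|(c)\le C\phi .
\end{equation}

We also need the free volume $Z(\ud a)=z\,1\{\dist(a,\omega)>1\}\,\ud a$, and the number $N^0(c)$ of particles in $c$ that are \emph{isolated}, meaning that no other lies within distance one. By \eqref{gnz}, $\E N^0(c)=\E Z(c)$. The centred versions of $\Gamma(c)/\phi$, $Z(c)/\phi$ and $N^0(c)$ are regular. We call them $\xi^\Gamma$, $\xi^Z$ and $\xi^0$.

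\subsection{Inner region}\label{sec:inner}

We would like to write $\Gamma$ as a divergence and integrate by parts in $a$. The flux would then cross regions where $b$ is tiny or zero. To allow this, we push nearby particles away from $a$. Deformations that move whole clusters were used for hard discs, for a different purpose, by Richthammer \cite{Ric}.

Let $1\le K\le\log L$. A \emph{large cluster} is a $7$-component with more than $K$ particles. A point $a$ is \emph{admissible} if its distance from every large cluster exceeds $5$. We refer to $3$-components as \emph{groups}. Let $\eta$ equal $1$ on $[0,1]$, $(3-r)/2$ on $[1,3]$, and $0$ beyond. For admissible $a$ and $s\in[0,1]$, the map $\mathcal T_{a,s}$ moves each particle of each group $\mathcal C$ radially away from $a$ by the distance $s\,\eta(\dist(a,\mathcal C))$. We set
\[
\tilde g(a,\omega)=g(\mathcal T_{a,1}\omega+a).
\]
As a function of $a$, this is bounded and locally Lipschitz away from $\omega$, with gradient $O(1/\dist(a,\omega))$ near $\omega$. It is therefore in $W^{1,1}_{\rm loc}$, since $d\ge2$.

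Let $n(a,\omega)$ be the number of particles within distance $5$ of $a$. For $a\in\omega$, let $k_a$ be the size of its $5$-component.

\begin{lemma}\label{push}
Let a measure $\Sigma(\ud a,\omega)$ and a vector field $\Phi(a,\omega)$ be compactly supported in the admissible set, with $\Sigma=\nabla_a\cdot\Phi$. Suppose that $\Sigma$ satisfies \eqref{dom} and that $|\Phi|\le C\phi\,(n+J)$, where $J(a,\omega)\ge1$ changes by at most $C$ when a particle is added. Then $\E\int g(\omega+a)\,\Sigma(\ud a)=\E[\hat V\cdot\nabla g]$ for a field $\hat V$ with
\begin{equation}\label{Vhat}
|\hat V(\omega)|^2\le\sum_{a\in\omega:\ k_a\le C_1K}A^{k_a}J(a,\omega)^2 .
\end{equation}
The constants $A\ge2$ and $C_1\ge1$ do not depend on $K$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{two}
\int g(\omega+a)\,\Sigma(\ud a)=-\int\!\!\int_0^1\partial_s\,g(\mathcal T_{a,s}\omega+a)\,\ud s\,\Sigma(\ud a)-\int\Phi\cdot\nabla_a\tilde g\,\ud a .
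\end{equation}
By the chain rule, the expectation of the right side is the integral of $\nabla g$ against a vector measure in the variable $\omega'=\mathcal T_{a,s}\omega+a$. We bound its density with respect to $\nu$.

\emph{Size.} Let $k$ be the size of the $5$-component of $a$ in $\omega'$. Displacements are at most one, so this component contains every moved particle. Hence $n(a,\omega)\le k$ and $J(a,\omega)\le CkJ(a,\omega')$. Its members other than $a$ come from $7$-components of $\omega$ within distance $5$ of $a$. There are boundedly many of these and none is large, so $k\le C_1K$. In particular the motion takes place in a Euclidean patch of the torus.

\emph{Multiplicity and Jacobian.} Boundedly many groups move. Given $\omega'$ and $a$, there are thus at most $C^k$ ways to specify which particles form which moved group. Fix one of them, and fix $s$. The map is then injective, because $1+s\eta'\ge1/2$. Let $r_j$ and $r_j'$ be the old and new distances from $a$. In polar coordinates the Jacobian is at least $C^{-1}\prod_j(r_j'/r_j)^{d-1}$. The derivative of the new position $x_j'$ in $s$ is at most one. Its derivative in $a$ is at most $Cr_j'/r_j$, which the Jacobian absorbs. The product of activities changes by a factor of at most $C^k$.

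\emph{Boltzmann factors.} Within a group, the map is the identity plus the gradient of a convex function, so no distance decreases. Particles in different groups stay more than one apart, and no distance to $a$ decreases. Hence no pair factor $\beta$ decreases. This bounds the weight $e^{-U(\omega)}b(a,\omega)$ from the first part of \eqref{dom} by $e^{-U(\omega')}$. In the term with $\Phi$ we have $s=1$, and all particles end more than one away from $a$, so that $\phi e^{-U(\omega)}\le Cz(a)e^{-U(\omega')}$. In the second part of \eqref{dom} there are at most $k$ choices of $y$, each with $r_y\le1$ and $r_y'=r_y+s$. The missing factor for the pair $(a,y)$ is restored by
\[
\int_0^1\beta'(r_y'-s)\,1\{s<r_y'\}\,\ud s\le\beta(r_y').
\]

Finally, the integral over $a$ with weight $z(a)$ becomes a sum over $a\in\omega'$. The component of $\hat V$ on a particle $x$ is therefore at most $\sum_aC^{k_a}J(a,\omega')1\{k_a\le C_1K\}$, summed over the $5$-component of $x$. The Cauchy--Schwarz inequality gives \eqref{Vhat}.
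\end{proof}

\subsection{Outer region}\label{sec:outer}

We now construct the flux on scales between one and $L$. The use of a flow to trade fluctuations for dissipation follows \cite{JM}; here the flow must also avoid the large clusters.

Mark every cell within distance $7$ of a large cluster. Starting from $\Lambda$, divide each dyadic cube that contains a marked cell into its $2^d$ children, stopping at unit cells. This gives a partition $\mathcal P(\omega)$ into $m$ cubes. We \emph{keep} a cube $Q\in\mathcal P$ if it is not a marked cell and $Z(Q)\ge\frac12\int_Qz$. Let $B(\omega)$ be the union of the other cubes, and put
\[
\gamma_Q=\frac{\Gamma(Q)}{Z(Q)},\qquad \Sigma=\sum_{Q\text{ kept}}(\Gamma-\gamma_QZ)|_Q .
\]
Write $l_Q$ for the side of $Q$ and $\bar\xi_Q$ for the average of $\xi$ over $Q$. By \eqref{mean},
\begin{equation}\label{gam}
|\gamma_Q|\le C\big(|\bar\xi^\Gamma_Q|+L^{-2}\big)\le C .
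\end{equation}
So $\Sigma$ satisfies \eqref{dom}, and it has zero mass on each kept cube. We write it as a divergence in two steps.

First we make it uniform on each cell $c$ of a kept cube. The restriction $\Sigma|_c$ consists of a density $O(\phi)$ and, for each $y$ within distance one of $c$, a mixture of surface densities $O(\phi)$ on spheres about $y$. Move each surface element radially outwards by a distance uniform in $[0,1]$. The flux and the resulting density are both $O(\phi)$ for each $y$, and they lie in the cube $c^+$ of side three about $c$. A bounded function of mean zero on $c^+$ is the divergence of a comparably bounded field supported in $c^+$, as one sees by integrating one coordinate at a time. Thus
\[
\Sigma|_c-\Sigma(c)1_c\,\ud a=\nabla\cdot\Phi_c,\qquad |\Phi_c|\le C\phi\,(1+n(a,\omega))\,1_{c^+},
\]
where we used $2\sqrt d+1<5$. All of $c^+$ is admissible, since $7-\sqrt d>5$.

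Second, we use the Haar basis. Each $L^2$-normalized Haar function on a dyadic cube of side $l\ge2$ is odd in some coordinate. Its primitive in that direction is a vector field supported in the cube, affine on cells and bounded by $l^{1-d/2}$. Summing over subcubes defines a linear map $\mathcal H_Q$ with $\nabla\cdot\mathcal H_Q\xi=(\xi-\bar\xi_Q)1_Q$ and $|\mathcal H_Q\xi|\le Cl_Q\|\xi\|_\infty$. Taking all dyadic cubes containing $c$, we define the seminorm
\begin{equation}\label{max}
\cM_c(\xi)=\max_{Q\supseteq c}\Big(\sup_c|\mathcal H_Q\xi|+l_Q|\bar\xi_Q|\Big)\le C\sum_{Q\supseteq c}l_Q^{1-d}\|\xi\|_{\ell^1(Q)} .
\end{equation}
It does not depend on the partition, and it is bounded by both $C\|\xi\|_1$ and $CL\|\xi\|_\infty$.

Let $\Phi$ be the sum of the fields $\Phi_c$ and of $\mathcal H_Q$ applied to the cell masses $\Sigma(c)$, over the kept cubes. Then $\Sigma=\nabla\cdot\Phi$. We split $\Gamma$ and $Z$ into their means and fluctuations. The means contribute at most $C\phi\,l_Q(L^{-2}+|\gamma_Q|)$ to $\Phi$. By \eqref{gam}, Lemma \ref{push} therefore applies with
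\[
J(a,\omega)=1+\cM_c(\xi^\Gamma)+\cM_c(\xi^Z),\qquad a\in c .
\]
Adding a particle changes a regular vector by $O(1)$ in $\ell^1$, so it changes $J$ by $O(1)$, as required. No constant so far depends on $K$, and we now fix $K$ by
\begin{equation}\label{K}
(2A^2)^{C_1K}=L .
\end{equation}

Let $\gamma(x,\omega)=\gamma_Q$ if $x$ lies in a kept cube $Q$, and $\gamma(x,\omega)=0$ otherwise. From \eqref{rep}, Lemma \ref{push} and \eqref{gnz},
\begin{equation}\label{split}
\cD_v(g)=\E[\hat V\cdot\nabla g+R_1g]+\E\int_{B(\omega)}g(\omega+a)\,\Gamma(\ud a),
\end{equation}
where $R_1=\sum_{x\text{ isolated}}\gamma(x,\omega-x)-\Gamma(\Lambda)$.

\subsection{Size of the defect}\label{sec:size}

We call $X\ge0$ \emph{controlled} if $\E e^{\lambda X}\le e^{C\cE}$ for some constants $\lambda,C>0$. By H\"older's inequality, sums of controlled variables are controlled. We consider the three terms of \eqref{split} in turn.

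\paragraph{The gradient term.}
Let $\mathcal G$ be the event that $\sum_{a:\,k_a\le C_1K}(2A^2)^{k_a}\le L^d$. Apply \eqref{clus} with $g(k)=L^{-1}k(2A^2)^k1\{k\le C_1K\}$. By \eqref{K}, $g(k)\le k$, so $e^{g(k)}-1\le g(k)e^k$. For small $\phi_0$ the right side of \eqref{clus} is at most $\exp(L^{d-1}/2)$, and Markov's inequality gives
\begin{equation}\label{Gc}
\nu(\mathcal G^c)\le\exp(-L^{d-1}/2).
\end{equation}
Let $w_c$ be the sum of the weights $A^{k_a}$ in \eqref{Vhat} over $a\in c$. The particles of a cell lie in one $5$-component, so $\sum_cw_c^2\le L^d$ on $\mathcal G$. By the Cauchy--Schwarz inequality,
\[
L^{-2}|\hat V|^21_{\mathcal G}\le C\big(L^{d-2}+\|\xi^\Gamma\|_*^2+\|\xi^Z\|_*^2\big),\qquad
\|\xi\|_*=L^{d/4-1}\Big(\sum_c\cM_c(\xi)^4\Big)^{1/4}.
\]
The term of side $l$ on the right of \eqref{max} has $\ell^4$ norm in $c$ at most $Cl^{1-d/4}\|\xi\|_2$. Summing over dyadic $l$ gives $\|\xi\|_*\le C\|\xi\|_2$.

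The Haar coefficients of $\mathsf G$ are independent. At each vertex of $c$, the values of $\mathcal H_Q\mathsf G$ therefore form a Gaussian martingale as $Q$ grows, with increments of variance $O(l_Q^{2-d})$. Also $l_Q\bar{\mathsf G}_Q$ has variance $l_Q^{2-d}$. Doob's inequality gives $\E\cM_c(\mathsf G)^4\le C(\sum_ll^{2-d})^2$, and so $(\E\|\mathsf G\|_*)^2\le C\cE$. By \eqref{tal}, $L^{-2}|\hat V|^21_{\mathcal G}$ is controlled. For every configuration of $N$ particles, \eqref{Vhat} and \eqref{K} also give $L^{-2}|\hat V|^2\le CL^{d+1}$.

\paragraph{The term $R_1$.}
A large cluster of $k$ particles has a spanning tree of length at most $7k$. Its marked cells therefore meet at most $C(1+k/l)$ dyadic cubes of side $l$. Summing over $l$ and using $k>K\ge(\log L)/C$ gives $m\le1+Cn_*$, where $n_*$ is the number of particles in large clusters. By \eqref{clus} with $g(k)=k1\{k>K\}$, we have $\E e^{n_*}\le e$ for small $\phi_0$. So $m$ is controlled.

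Next put
\[
\Xi=\sum_{Q\in\mathcal P}|Q|\big(|\bar\xi^\Gamma_Q|^2+|\bar\xi^Z_Q|^2+|\bar\xi^0_Q|^2\big).
\]
For a fixed partition, each of the three sums is the squared norm of an orthogonal projection of rank $m$, so \eqref{tal} gives $\E e^{\lambda\Xi}\le e^{Cm}$. There are at most $4^m$ dyadic partitions into $m$ cubes. Summing over them gives $\E e^{\lambda\Xi-C'm}\le1$ for the actual partition, and hence $\Xi$ is controlled. Since $\E Z(Q)\ge\frac34\int_Qz$, an unmarked cube in $B$ has $|\bar\xi^Z_Q|\ge1/C$. Thus $|B|\le m+C\Xi$ is controlled too.

Suppose that $x\in\omega$ lies in a kept cube $Q$. Then $x$ is in no large cluster, so removing it leaves the partition unchanged. The cube is still kept, because $Z(Q)$ can only increase, and $\gamma_Q$ changes by at most $C/|Q|$. Since $N^0(Q)\le C|Q|$,
\[
R_1=\sum_{Q\text{ kept}}\gamma_Q\big(N^0(Q)-Z(Q)\big)+O(m+|B|).
\]
By \eqref{gam} and $\E N^0(Q)=\E Z(Q)$, we obtain $|R_1|\le C(\Xi+m)$, which is controlled. We also have $|R_1|\le CL^d$ always.

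\paragraph{The last term for $d=3$.}
Here $b>0$ almost everywhere, so \eqref{gnz} writes this term as $\E[R_2g]$. We have just seen that $x\in B(\omega-x)$ implies $x\in B(\omega)$. Let $B^+$ be $B$ together with its adjacent cells. By \eqref{dom} and \eqref{soft},
\[
|R_2|\le C\sum_{x\in\omega\cap B}\Big(1+\sum_{y\ne x,\ |x-y|\le1}\big[1-\log\beta(|x-y|)\big]\Big)\le CS(B),
\]
where $S(B)=|\omega\cap B^+|+U(\omega\cap B^+)$. For the second inequality, divide the cells into subcubes so small that every pair in a subcube has energy at least $1/C$. The number of pairs within distance one is bounded by a constant times the sum of the squared occupation numbers of these subcubes.

For a fixed set $B$, condition on the particles outside $B^+$. The conditional partition function is at least one and $u\ge0$, so $\E e^{S(B)}\le\exp(e\int_{B^+}z)\le e^{|B|}$. There are at most $8^m$ pairs $(\mathcal P,B)$ with $m$ cubes. Hence $\E e^{S(B)-|B|-3m}\le1$ for the actual pair, and $|R_2|$ is controlled. We take $R=R_1+R_2$, and let $\cN$ be the set of $N$-particle configurations outside $\mathcal G$.

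\paragraph{The last term for $d=2$.}
Now $\Gamma$ may be singular, and we remove this term by a cutoff. Let $\mathcal G'\subset\Lambda^N$ be the set on which every $9$-component has at most $K$ particles. Its complement in $\Lambda^N$ has $\nu$-measure at most $L^2(C\phi)^K$. Put $\chi=(1-\dist(\cdot,\mathcal G'))_+$, using Euclidean distance in $\Lambda^N$.

If $\omega+a$ lies in a small neighbourhood of the support of $\chi$, then $\omega$ has no large cluster, and $\mathcal P=\{\Lambda\}$. Moreover $Z(\Lambda)\ge\int z-C\phi N\ge\frac12\int z$, so $B$ is empty. We apply \eqref{split} to $\chi g$, by mollification, and the definition \eqref{defect} to $(1-\chi)g$. This replaces $\hat V$ by $\chi\hat V+(1-\chi)\vec v$ and gives
\[
R=\chi R_1+(\hat V-\vec v)\cdot\nabla\chi-(1-\chi)\big(\la\sigma_v\ra-\E\la\sigma_v\ra\big).
\]
The new pair equals $(\hat V,R_1)$ almost everywhere on $\mathcal G'$, and both its members are $O(L^{5/2})$ everywhere. We let $\cN$ be the set of $N$-particle configurations outside $\mathcal G\cap\mathcal G'$.

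In both dimensions we return to the original units, which divides the vector field by $L$. Using \eqref{Gc} and \eqref{K} to bound $\nu(\cN)$, we have proved the following.

\begin{proposition}\label{prop}
For every $M$ there is $\phi_0>0$ with the following property. There is a set $\cN\subset\Omega^N$, independent of $t$ and $v$, with $\nu_t(\cN)\le e^{-M\cE}$. For $t\le T$ and $\|v\|_{C^3}\le C_0$ there are a bounded field $V$ and functions $R$ and $X\ge0$ such that, for symmetric $g$ on $\Omega^N$,
\[
\cD_v(g)=\E[V\cdot\nabla g+Rg],\qquad |V|^2+|R|\le X+\kappa,\qquad \E e^{\lambda X}\le e^{C\cE},
\]
where $\kappa=L^{d+2}1_{\cN}$. The constants $\lambda$ and $C$ do not depend on $M$.
\end{proposition}

The identity extends by continuity in the norm $\E|\nabla g|+(\E g^2)^{1/2}$, which covers the functions used below.

\subsection{Reduced Fokker--Planck equation}\label{sec:red}

We first show that the particles rarely visit $\cN$. Let $\tilde h$ solve \eqref{fph} with the extra term $-\E[\kappa g\tilde h]$, which removes mass at rate $\kappa$, and with the same initial value as $h$. Then
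\[
0\le\tilde h\le h,\qquad \E[h-\tilde h]=\int_0^t\E[\kappa\tilde h]\,\ud s .
\]
As in Gross's proof of hypercontractivity \cite{Gro}, we use a time-dependent exponent, defined by $1-1/q=\frac12e^{-t/\lambda}$. Then $q'/q=-(q-1)/\lambda$. Put $y=\E\tilde h^q$. In \eqref{theta}, the dissipation absorbs the term in $V$ at a cost $(q-1)|V|^2\tilde h^q$, and the removal term $-q\kappa\tilde h^q$ absorbs $\kappa$. Hence
\[
y'\le(q-1)\E[X\tilde h^q]-\frac{q-1}{\lambda}\E[\tilde h^q\log\tilde h^q]\le\frac{q-1}{\lambda}\,y\,(C\cE-\log y).
\]
The second step is the entropy inequality $\lambda\E[Xg]\le\E[g\log g]+\log\E e^{\lambda X}$ for the density $g=\tilde h^q/y$.

Initially $y=1/\pi_N$, so \eqref{piN} gives $\log y\le C\cE$ on $[0,T]$. By H\"older's inequality, $\E[\tilde h1_\cN]\le\exp(C\cE-\frac12e^{-T/\lambda}M\cE)$. Since $\cE\ge\log L$, we can fix $M$, and with it $\phi_0$, so that
\[
\E_P\kappa\le L^{d+2}(1+TL^{d+2})\sup_{t\le T}\E[\tilde h1_\cN]\le1 .
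\]

Now let $H=\E[h\log h]$ and $\mathcal I=\E[|\nabla h|^2/h]$. Equation \eqref{theta}, Proposition \ref{prop} and the entropy inequality give
\[
H'\le-\tfrac12\mathcal I+\E_P[X+\kappa]\le-\tfrac12\mathcal I+C(H+\cE).
\]
Since $H(0)=-\log\pi_N$, Gronwall's lemma yields
\begin{equation}\label{ent}
\sup_{t\le T}H+\int_0^T\mathcal I\,\ud t\le C\cE .
\end{equation}
Consequently $\E_P[|V|^2+|R|]\le C\cE$ for every field covered by the proposition. By linearity in the field, if $\chi$ is symmetric and $|\chi|+|\nabla\chi|\le C$, then
\begin{equation}\label{bg}
|\cD_w(\chi h)|\le C\|w\|_{C^3}(\mathcal I+\cE).
\end{equation}

To pass to the one-particle density, fix $t\le T$ and $\psi$ with $\|\psi\|_{C^5}\le1$. Solve the backward equation
\begin{equation}\label{back}
\partial_s\psi_s+\Pi'(p)\Delta\psi_s+f\cdot\nabla\psi_s=0,\qquad \psi_t=\psi .
\end{equation}
Schauder estimates give $\|\psi_s\|_{C^4}\le C$. With $w=\nabla\psi_s$, equation \eqref{back} says that $\partial_s\psi_s+v_*\cdot\nabla\psi_s=\sigma_w$. In particular $\frac{\ud}{\ud s}\int p\psi_s=\int p\sigma_w$. Put
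\[
Y_s=N^{-1/2}\Big(\la\psi_s\ra-N\int p\,\psi_s\Big),
\]
so that $|\nabla Y_s|\le C$. If $F'$ and $F''$ are bounded, \eqref{fph} and \eqref{defect} give
\[
\frac{\ud}{\ud s}\E_PF(Y_s)=\frac1N\E_P\big[F''(Y_s)\la|w|^2\ra\big]-\frac{\cD_w(F'(Y_s)h)}{\sqrt N}+\frac{\E_PF'(Y_s)}{\sqrt N}\int(\rho-Np)\,\sigma_w .
\]
By \eqref{rho}, \eqref{ent} and \eqref{bg}, uniformly for $\tau\le t$,
\begin{equation}\label{dyn}
\E_PF(Y_\tau)-\E_PF(Y_0)=\frac1N\int_0^\tau\E_P\big[F''(Y_s)\la|\nabla\psi_s|^2\ra\big]\ud s+O\Big(\frac{\cE}{\sqrt N}\Big).
\end{equation}

At time zero, choose the constant $\bar\psi$ so that $(\psi_0-\bar\psi)/\mu'(p_0)$ has mean zero. Let $w_0=-p_0^{-1}\nabla\Delta^{-1}[(\psi_0-\bar\psi)/\mu'(p_0)]$. Then $\sigma_{w_0}=\psi_0-\bar\psi$, and on $\Omega^N$ we have $\la\sigma_{w_0}\ra-\E\la\sigma_{w_0}\ra=\sqrt NY_0+O(N\epsilon^2)$. Since $\mathcal I(0)=0$, \eqref{bg} with $\chi=F(Y_0)$ gives, for bounded $F$ and $F'$,
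\begin{equation}\label{stein}
\E_P[Y_0F(Y_0)]=\frac1N\E_P\big[F'(Y_0)\la w_0\cdot\nabla\psi_0\ra\big]+O\Big(\frac{\cE}{\sqrt N}\Big).
\end{equation}
Taking $F=1$ in \eqref{stein} and $F(y)=y$ in \eqref{dyn} gives $\E_PY_t=O(\cE/\sqrt N)$, which is \eqref{main}. Finally, the entropy of $P$ relative to $P^{\rm loc}$ is $H+\log\pi_N\le H$. We have obtained our main result.

\begin{theorem}\label{thm}
Let $d\in\{2,3\}$, and let $u,f,p_0,T$ be as in section \ref{sec:model}. There are $\phi_0>0$ and $C$ such that the following holds whenever $\epsilon\le N\epsilon^d\le\phi_0$. Let $p$ solve \eqref{virial} with initial value $p_0$, and let $P$ solve \eqref{fp} with initial value \eqref{loc}. Then, for $t\le T$ and $\psi\in C^5(\Omega)$,
\[
\int_{\Omega^N}P\log\frac{P}{P^{\rm loc}}\,\ud\vec x\le C\cE,\qquad
\Big|\int_\Omega\psi\,(p_N-p)\,\ud x\Big|\le C\|\psi\|_{C^5}\frac{\cE}{N}.
\]
\end{theorem}

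\section{Results}\label{sec:results}

\subsection{The hard-disc potential}

Hard discs of diameter $\epsilon$ correspond to $d=2$ and $u=\infty$ on $(0,1]$. The classical virial coefficients are $\alpha_u/2=\pi/2$ and $B_3=\pi^2/3-\sqrt3\pi/4$. By Theorem \ref{thm}, the density of reflecting Brownian discs follows
\[
\partial_tp=\nabla\cdot\Big\{\Big[1+\pi\phi p+\Big(\pi^2-\frac{3\sqrt3\pi}{4}\Big)\phi^2p^2+\cdots\Big]\nabla p-fp\Big\},
\]
with weak error $O(N^{-1}\log N)$ when the whole series is retained. The first two terms are those derived formally in \cite{BC}.

\subsection{Comparison with the MAE and mean-field models}

Let $p^{\rm MAE}$ solve \eqref{mae}, and let $p^{\rm free}$ solve the equation with $\phi=0$, both starting from $p_0$. The function $p^{\rm MAE}$ is analytic in $(N-1)\epsilon^d=\phi-\epsilon^d$, and $\epsilon^d\le\cE/N$. Comparing its expansion with that of $p$ and applying Theorem \ref{thm} gives
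\begin{equation}\label{cmp}
\int\psi\,(p_N-p^{\rm MAE})\,\ud x=\phi^2\int\psi\,r\,\ud x+O\Big(\phi^3+\frac{\cE}{N}\Big),
\end{equation}
where
\[
\partial_tr=\Delta r-\nabla\cdot(fr)+B_3\Delta(p^{\rm free})^3,\qquad r(\cdot,0)=0 .
\]
The right side of \eqref{cmp} is $o(\phi)$ if $\phi\to0$ with $\phi\gg\epsilon\sqrt{\log(1/\epsilon)}$. In this range the MAE model gives the correct first correction to free diffusion.

If $p_0$ is not constant, then $\partial_tr(\cdot,0)\not\equiv0$, because $B_3>0$. So, as $\epsilon\to0$ at small fixed $\phi$, the error of the MAE model is exactly of order $\phi^2$, whereas that of \eqref{virial} tends to zero. The localized mean-field model in \cite{BCR} replaces $\alpha_u$ by $\int u(|y|)\,\ud y>\alpha_u$. When this integral is finite, the same argument shows that its error is exactly of order $\phi$.

\subsection{Comparison with the particle-level model}

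Equations \eqref{dyn} and \eqref{stein} also describe a single realization. Take $F=\tanh$ in \eqref{stein} and use \eqref{sizes} to obtain $\E_P|Y_0|\le C$. Then $F(y)=\sqrt{1+y^2}$ in \eqref{dyn} gives
\begin{equation}\label{lln}
\E_P\Big|\frac1N\sum_i\psi(X_i(t))-\int\psi\,p\,\ud x\Big|\le\frac{C\|\psi\|_{C^5}}{\sqrt N}.
\end{equation}

Now let $\psi$ be smooth and let $N\to\infty$ at fixed $\phi$, so that $\cE/\sqrt N\to0$. By \eqref{lln}, the empirical averages in \eqref{dyn} and \eqref{stein} may be replaced by integrals against $p$. We take $F(y)=e^{iky}$. As in Stein's method, \eqref{stein} becomes
\[
\partial_k\E_Pe^{ikY_0}=-k\Big(\int p_0\,w_0\cdot\nabla\psi_0\Big)\E_Pe^{ikY_0}+o(1),
\]
locally uniformly in $k$. Equation \eqref{dyn} becomes
\[
\E_Pe^{ikY_\tau}=\E_Pe^{ikY_0}-k^2\int_0^\tau\Big(\int p|\nabla\psi_s|^2\Big)\E_Pe^{ikY_s}\,\ud s+o(1).
\]
Solving these two linear equations shows that $Y_t$ converges in law to a centred Gaussian variable with variance
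\[
\int_\Omega\frac{(\psi_0-\bar\psi)^2}{\mu'(p_0)}\,\ud x+2\int_0^t\!\!\int_\Omega p\,|\nabla\psi_s|^2\,\ud x\,\ud s .
\]
This is positive for nonconstant $\psi$, so the rate in \eqref{lln} is optimal.

\section{Discussion and conclusions}\label{sec:disc}

We have bounded the difference between a system of repulsive Brownian particles and the diffusion equation with the full equilibrium pressure. The bound proves the first-order model of \cite{BCR} for potentials of finite range, and it remains accurate when all higher orders in the concentration are included. At low concentration it adds singular potentials, hard discs, rates and nonequilibrium fluctuations to the hydrodynamic limit of \cite{BL}.

Several cases are not covered. The threshold $\phi_0$ is not explicit and depends on the data and on $T$. The condition $\phi\ge\epsilon$ excludes the limit $\epsilon\to0$ at fixed $N$, which the formal expansion allows. The particles start in local equilibrium, so independent initial positions would require an analysis of the initial layer. Attractive parts and infinite tails are excluded because Lemma \ref{push} relies on the motion never raising the energy. We also do not claim that the weak rate \eqref{main} is optimal.

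The main remaining case is that of hard spheres in three dimensions. Assumption \eqref{soft} enters the estimates only in the last term of \eqref{split}. For $d=2$ we could discard every configuration with a large cluster, since these have probability below $e^{-M\cE}$. For $d=3$ they are not that rare, and a bound on the contact forces inside large clusters would be needed.

\end{document}
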